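\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\FB}{\operatorname{FB}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}

\title[Topological types of one-phase free boundaries]{Finiteness of Topological Types in the Critical Dimension for the One-Phase Free Boundary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Edelen and Engelstein \cite{EE19} bounded the number of singular points of a minimizing one-phase free boundary in the first dimension where such points occur. One may ask whether the whole topology of the free boundary is bounded as well. We show that it is: up to homeomorphisms that are smooth away from the singular points, only finitely many free boundaries occur, both in a ball and in the whole space. No integrability or classification of cones is assumed. In $\R^3$ the same holds for all non-degenerate weak solutions with given constants, without any stability assumption. In particular, entire classical solutions in $\R^3$ whose zero set has upper density at least $\delta>0$ at infinity have finitely many diffeomorphism types, and this fails for $\delta=0$. These results are one-phase counterparts of a theorem of Edelen \cite{E24} on minimal hypersurfaces. The proof iterates the blow-up argument of Jeong \cite{J26}.
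\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $D\subseteq\R^d$ be open, $d\ge2$. The one-phase problem concerns nonnegative critical points of the Alt--Caffarelli energy
\[
\int_D|\nabla u|^2+\chi_{\{u>0\}}\,dx .
\]
We write $\FB(u):=\partial\{u>0\}\cap D$ for the free boundary and $\Omega(u):=\overline{\{u>0\}}\cap D$ for the closed positive phase. The Euler--Lagrange equation is
\begin{equation}\label{EL}
\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\FB(u).
\end{equation}
A point of $\FB(u)$ is \emph{regular} if, near it, $\FB(u)$ is a smooth hypersurface with $\{u>0\}$ on one side. The other points form $\Sing(u)$. A \emph{classical solution} has only regular points, is smooth up to the free boundary, and satisfies \eqref{EL}.

Alt and Caffarelli \cite{AC81} showed that flat free boundaries are regular, and Weiss \cite{W98} showed that blow-ups are one-homogeneous. Let $d^*$ be the least dimension admitting a non-flat minimizing cone. Then $5\le d^*\le7$ by \cite{CJK04,JS15,DSJ09}, and the preprint \cite{O26} announces that $d^*=7$. We do not use this value.

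For $d<d^*$, minimizing free boundaries satisfy interior curvature estimates, and these bound their topology. For $d=d^*$ there is no curvature estimate. Smooth free boundaries can converge to a singular cone, as the leaves of the De Silva--Jerison--Shahgholian foliation \cite{DSJS22} do, and topology can then disappear into the vertex.

\begin{question}\label{Q1}
In dimension $d^*$, is the topology of a minimizing free boundary locally bounded by a dimensional constant? Are there only finitely many topological types of entire minimizers?
\end{question}

Without minimality, singular cones already exist in $\R^3$ \cite{AC81}, so the corresponding question arises in the physical dimension.

\begin{question}\label{Q2}
Under what condition is the topology of a solution in $\R^3$ bounded, if the solution is not assumed to be minimizing or stable?
\end{question}

Several results bear on Question \ref{Q1}. Edelen and Engelstein \cite{EE19} bounded the number of singular points. Engelstein, Spolaor and Velichkov \cite{ESV20} proved that, near an isolated singularity, the free boundary is a graph over its unique tangent cone. The size of that neighborhood depends on the solution, so this gives no uniform bound. Uniqueness of isolated tangent cones was extended to non-minimizers by Engelstein, Restrepo and Zhao \cite{ERZ25} in the integrable case, and by Carducci and Velichkov \cite{CV26} in general. Edelen, Spolaor and Velichkov \cite{EdSV24} showed that, for minimizers, closeness to a cone propagates across an annulus of small energy drop.

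The closest earlier result is due to Jeong \cite{J26}. A non-degenerate weak solution near a \emph{strongly integrable minimizing} cone with an isolated singularity has a free boundary that is a small graph over that of the cone, or of a leaf of its foliation, up to a rigid motion. This determines the topology near such a cone. However, the cones in dimension $d^*$ have not been classified, and they are not all known to be strongly integrable.

For Question \ref{Q2}, some condition is needed. There are planar solutions whose zero set is a periodic row of holes \cite{BSS76}, and cones in $\R^3$ whose link has arbitrarily many boundary components \cite{HKM25}. Classification theorems are available in the plane under a topological hypothesis \cite{T14}, and in $\R^3$ and $\R^4$ for entire classical solutions of finite Morse index \cite{FFS26,FS26}.

The model for our results is the following theorem on minimal hypersurfaces.

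\begin{theorem}[\cite{E24}]
In a closed Riemannian $8$-manifold, consider the closed embedded minimal hypersurfaces with finite singular set, area at most $\Lambda$ and index at most $I$. They fall into finitely many classes under homeomorphisms that restrict to diffeomorphisms of the regular parts.
\end{theorem}

\subsection{Main results}
Let $d^{\rm st}$ be the least dimension admitting a non-flat stable cone that is regular away from the origin. By \cite{CJK04,JS15}, $5\le d^{\rm st}\le d^*$. Throughout the paper, $\C$ is one of the following classes (see Section \ref{S:classes}), and $\C(D)$ is the set of its members defined on $D$.
\begin{itemize}
\item[(A)] Minimizers, with $d\le d^*$.
\item[(B)] $(c_1,c_2,c_3)$-non-degenerate weak solutions, with $d=3$.
\item[(C)] $(c_1,c_2,c_3)$-non-degenerate weak solutions of Morse index at most $I$, with $d\le d^{\rm st}$.
\end{itemize}

A \emph{model} is a pair $(K,\Sigma)$, with $K\subseteq\overline B_1$ closed and $\Sigma\subset B_1$ finite, having two properties. Away from $\Sigma$, $K$ is the intersection of $\overline B_1$ with a smooth closed domain whose boundary is transversal to $\partial B_1$. Near each point of $\Sigma$, $K$ is a cone over a smooth closed domain of the sphere.

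\begin{theorem}\label{T:main}
There are finitely many models $(K_j,\Sigma_j)$, depending only on $\C$, with the following properties.
\begin{enumerate}
\item For every $u\in\C(B_2)$ there are $r\in(1,\frac32)$, an index $j$ and a homeomorphism $\psi:\overline B_r\to\overline B_1$ such that
\[
\psi(\Omega(u)\cap\overline B_r)=K_j,\qquad \psi(\Sing(u)\cap\overline B_r)=\Sigma_j .
\]
\item For every $u\in\C(\R^d)$ there are an index $j$ and a homeomorphism $\psi:\R^d\to B_1$ such that $\psi(\Omega(u))=K_j\cap B_1$ and $\psi(\Sing(u))=\Sigma_j$.
\end{enumerate}
In both cases $\psi$ is a diffeomorphism away from $\Sing(u)$.
\end{theorem}

In particular, all Betti numbers of the free boundary and of the two phases in $\overline B_r$ are bounded in terms of $\C$ alone. Case (A) answers Question \ref{Q1}.

Our answer to Question \ref{Q2} involves Weiss' energy $W$, recalled in Section \ref{S:weiss}. Write $\omega:=|B_1|$. A half-space solution has energy $\omega/2$.

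\begin{theorem}\label{T:classical}
Let $d=3$ and $\delta\in(0,1)$. There are finitely many models, depending only on $\delta$, such that the following hold.
\begin{enumerate}
\item Theorem \ref{T:main}(1) applies to every classical solution in $B_4$ with $W(u;x,1)\le(1-\delta)\omega$ for all $x\in\FB(u)\cap B_2$.
\item Theorem \ref{T:main}(2) applies to every entire classical solution with
\begin{equation}\label{fat}
\limsup_{R\to\infty}\frac{|\{u=0\}\cap B_R|}{|B_R|}\ge\delta .
\end{equation}
\end{enumerate}
Both statements are false for $\delta=0$.
\end{theorem}

The analytic input is an estimate that does not deteriorate with the number of scales. We write $u_{x,r}(y):=u(x+ry)/r$ and $S:=\partial B_1$.

\begin{theorem}\label{T:length}
The set $\D$ of densities of cones in $\C$ is finite. Moreover, there are $C$ and $\vartheta\in(0,\frac12]$, depending only on $\C$, such that every $u\in\C(B_4)$ with $0\in\FB(u)$ satisfies
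\[
\|u-u_{0,s}\|_{L^2(S)}\le\int_s^1\|\partial_ru_{0,r}\|_{L^2(S)}\,dr\le C\big(W(u;0,3)-W(u;0,s/3)\big)^{\vartheta}\qquad(0<s\le1).
\]
\end{theorem}

The proofs use compactness and give no explicit bound on the number of models. We make no claim about minimizers in dimensions $d>d^*$, where cones can have non-isolated singularities.

\subsection{Outline of the proof}
Suppose that $u_i$ converges to a solution with a singular point of density $\Theta$. We use the choice of center and scale made in \cite{J26}, which comes from \cite{E24}. Let $r_i$ be the smallest radius at which the Weiss energy at some center $x_i$ reaches $\Theta-\beta$. Between the scales $r_i$ and $1$ the energy is nearly constant. By Theorem \ref{T:length}, the free boundary is a graph over a single cone in this range, so it carries no new topology there. Blowing up at $(x_i,r_i)$ gives an entire solution $v$.

In \cite{J26}, $v$ is identified by the rigidity theorem of \cite{ERZ25}, which requires strong integrability. We do not identify $v$. We use only that, because $r_i$ is minimal over \emph{all} centers, each singular point of $v$ has density less than $\Theta$. Since $\D$ is finite, we can argue by induction on the density. This is the scheme of Edelen's cone decomposition \cite{E24}, and related bubble-tree arguments appear in \cite{AnC91,CKM17}.

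What has to be supplied is Theorem \ref{T:length}, for solutions that need not minimize and for cones that need not be integrable. We prove it in Section \ref{S:loj} by Simon's method \cite{S83}, using a discrete inequality of the kind introduced by Colding and Minicozzi \cite{CM15}. The part of that section which concerns one fixed cone is close in content to \cite{ESV20,EdSV24,CV26}. We prove it in full because we need a version that is uniform over $\C$ and valid on both sides of the density of the cone.

\subsection{AI disclosure}
This paper, including its proofs, was written by an AI system. It has not been independently checked.

\section{Preliminaries}

\subsection{Classes of solutions}\label{S:classes}

\begin{definition}[\cite{AC81,J26}]\label{D:weak}
A nonnegative function $u\in C(D)\cap H^1_{\rm loc}(D)$ is a \emph{$(c_1,c_2,c_3)$-non-degenerate weak solution} if it is harmonic in $\{u>0\}$, this set has locally finite perimeter, $\Delta u=\mathcal H^{d-1}|_{\partial^*\{u>0\}}$ as distributions, and
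\begin{equation}\label{nondeg}
c_1r\le\frac1{\mathcal H^{d-1}(\partial B_r)}\int_{\partial B_r(x)}u\le c_2r,\qquad |\{u=0\}\cap B_r(x)|\ge c_3|B_r|
\end{equation}
whenever $x\in\FB(u)$ and $B_r(x)\Subset D$. Here $c_1,c_2,c_3>0$.
\end{definition}

Minimizers satisfy this definition with dimensional constants \cite{AC81}. On the regular part of the free boundary let $\nu:=\nabla u$, and put
\[
Q_u(\phi):=\int_{\{u>0\}}|\nabla\phi|^2+\int_{\FB(u)}(\partial_{\nu\nu}u)\,\phi^2,\qquad \phi\in C_c^\infty(D\setminus\Sing(u)).
\]
The \emph{Morse index} of $u$ is the largest dimension of a space on which $Q_u$ is negative definite. A solution of index zero is \emph{stable}. Each of the classes (A)--(C) is preserved by restriction, by rigid motions and by the rescalings $u\mapsto u_{x,r}$.

\subsection{Compactness and regularity}
The following facts are known. For (1) and (2), see \cite{AC81} and \cite[Section 2]{J26}, which uses \cite{W98,KW25}. Part (3) is the flatness theorem \cite[Theorem 8.1]{AC81} together with the higher regularity theory of \cite{KN77}.

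\begin{proposition}\label{P:compact}
Let $D$ be connected, and let $u_i\in\C(D_i)$, where every compact subset of $D$ lies in $D_i$ for large $i$. Suppose that all the sets $\FB(u_i)$ meet a fixed compact subset of $D$.
\begin{enumerate}
\item The $u_i$ are uniformly bounded and uniformly Lipschitz on compact subsets of $D$.
\item A subsequence converges to some $u\in\C(D)$, locally uniformly and in $H^1_{\rm loc}$. The positive phases converge in $L^1_{\rm loc}$, and the free boundaries converge locally in Hausdorff distance.
\item Near a regular point of $u$, the solutions $u_i$ have only regular points for large $i$. There $\FB(u_i)$ converges smoothly to $\FB(u)$, and $u_i$ is bounded in every $C^k$ norm on $\Omega(u_i)$.
\end{enumerate}
Moreover, a free boundary point is regular if one of its blow-ups is a half-space solution $(x\cdot e)^+$, $|e|=1$.
\end{proposition}

In class (C), the limit again has index at most $I$. Indeed, by (3), $Q_{u_i}\to Q_u$ on each finite-dimensional subspace of $C_c^\infty(D\setminus\Sing(u))$. From now on, $u_i\to u$ means convergence as in Proposition \ref{P:compact}.

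\subsection{Weiss' energy and cones}\label{S:weiss}
Weiss' energy is
\[
W(u;x,r):=\int_{B_1}\big(|\nabla u_{x,r}|^2+\chi_{\{u_{x,r}>0\}}\big)-\int_Su_{x,r}^2 .
\]
It is continuous in $(x,r)$ and under the convergence above. When the center is the origin, we use the notation
\[
z(t,\theta):=e^{-t}u(e^t\theta)\quad(\theta\in S),\qquad w(t):=W(u;0,e^t).
\]
For a nonnegative function $z$ on $S$, let
\[
E(z):=\int_{\{z>0\}}\big(|\nabla_Sz|^2-(d-1)z^2+1\big).
\]
Weak and classical solutions are stationary under inner variations \cite[Theorem 5.1]{W98}. Testing this with radial vector fields, and using $\int_{B_r}|\nabla u|^2=\int_{\partial B_r}u\,\partial_ru$, gives for almost every $t$
\begin{align}
w'(t)&=2\int_Sz_t^2,\label{mono}\\
w(t)&=e^{-dt}|\{u>0\}\cap B_{e^t}|+\int_Szz_t,\label{vol}\\
d\,w(t)&=E(z(t,\cdot))-\int_Sz_t^2 .\label{link}
\end{align}
Formula \eqref{mono} is Weiss' monotonicity formula. For $x\in\FB(u)$, the \emph{density} is $\Theta(u,x):=\lim_{r\downarrow0}W(u;x,r)$.

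A \emph{cone} is a nonzero one-homogeneous $U\in\C(\R^d)$, and its density is $\Theta(U):=\Theta(U,0)$. It is \emph{flat} if it is a half-space solution. Blow-ups at free boundary points are cones. By Proposition \ref{P:compact}, the set of cones is compact.

\begin{lemma}\label{L:cones}
Every cone is regular away from the origin, and every non-flat cone has density greater than $\omega/2$. For $u\in\C(D)$, the set $\Sing(u)$ has no accumulation point in $D$, and it consists of the free boundary points with $\Theta(u,x)>\omega/2$.
\end{lemma}

\begin{proof}
Suppose that a cone has a singular point other than the origin. Blowing up there gives a non-flat cone which is invariant along a line. Repeating this, we reach a cone that depends only on $m<d$ variables, and whose profile $V$ on $\R^m$ is non-flat and regular away from the origin.

If $m\le2$, then $\{V>0\}$ consists of one or two half-spaces. The second case contradicts \eqref{nondeg}, and in the first case $V$ is flat. Hence $m\ge3$, which is impossible in class (B). In class (A), $V$ is a minimizer with $m<d^*$, which is also impossible.

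In class (C), the cone is stable. Otherwise, dilates of a negative direction with disjoint supports would make its index infinite. Using test functions that vary slowly in the remaining $d-m$ variables, we see that $V$ is stable too. This contradicts $m<d^{\rm st}$.

Now let $U$ be any cone. By \eqref{nondeg} it has a free boundary point $p\ne0$, and $p$ is regular. The function $W(U;p,\cdot)$ increases from $\omega/2$ to $\Theta(U)$. If these numbers are equal, then $U$ is homogeneous about $p$, and so it is flat. This also proves the characterization of $\Sing(u)$.

Finally, suppose that singular points $x_i\ne x$ converge to $x\in D$. By Proposition \ref{P:compact}(3), blowing up at $x$ with the scales $|x_i-x|$ gives a cone with a singular point on $S$. We have just excluded this.
\end{proof}

\subsection{Classical solutions with energy below $\omega$}
We recall that a classical solution in $B_{2r}(x)$, with $x\in\FB(u)$, satisfies $|\nabla u|\le C(d)$ in $B_r(x)$ \cite[Lemma 11.19]{CS05}.

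\begin{lemma}\label{L:classical}
Let $u$ be a classical solution and $x\in\FB(u)$.
\begin{enumerate}
\item If $u$ is defined in $B_{2r}(x)$ and $W(u;x,r/2)\le(1-\delta)\omega$ with $\delta>0$, then \eqref{nondeg} holds on $B_r(x)$ with constants depending only on $d$ and $\delta$.
\item If $u$ is entire and satisfies \eqref{fat} with $\delta\ge0$, then $W(u;x,r)\le(1-\delta)\omega$ for all $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may take $x=0$ and $r=2$. The gradient bound gives the constant $c_2$, and it shows that $H(t):=\int_Sz(t,\cdot)^2\le C$ for $t\le0$. By monotonicity, $\omega/2\le w(t)\le(1-\delta)\omega$ for $t\le0$.

Suppose that $|\{u=0\}\cap B_1|\le\frac12\delta\omega e^{-dT}$. Then \eqref{vol} gives $H'\le-\delta\omega$ on $(-T,0)$, so $H(-T)\ge\delta\omega T$. This is impossible for $T=T(d,\delta)$ large, and we obtain the constant $c_3$.

Next, let $\eta$ be the mean of $u$ over $\partial B_2$. Since $u$ is subharmonic, $u\le C\eta$ in $B_{3/2}$. Hence
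\[
\int_{B_1}|\nabla u|^2\le C\eta^2,\qquad \mathcal H^{d-1}(\FB(u)\cap B_1)=\Delta u(B_1)\le C\eta .
\]
If $\eta$ is small, then the relative isoperimetric inequality and the lower bound on the zero set give $|\{u>0\}\cap B_1|\le C\eta^{d/(d-1)}$. Since $w(0)\ge\omega/2$, we conclude that $\eta\ge c(d,\delta)$.

(2) Condition \eqref{fat} does not depend on the center, so we may take $x=0$. The functions $z$ and $w$ are bounded, and therefore $\int_0^\infty\int_Sz_t^2<\infty$. Choose $R_j\to\infty$ realizing the upper limit in \eqref{fat}, and average \eqref{vol} over $t\in(\log R_j-\eta,\log R_j)$. The last term tends to zero, so $\lim_{t\to\infty}w(t)\le e^{d\eta}(1-\delta)\omega$. Let $\eta\to0$ and use monotonicity.
\end{proof}

\section{A uniform \L ojasiewicz inequality for Weiss' energy}\label{S:loj}

Fix a cone $U$ and $\alpha\in(0,1)$. By Lemma \ref{L:cones}, $\Gamma:=\{U>0\}\cap S$ has smooth boundary. Until the end of Lemma \ref{L:LS}, $\nabla$ and $\Delta$ are taken on $S$.

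We parametrize a function near $U|_S$, together with its positivity set, by a single function on $\overline\Gamma$. For small $f\in C^{2,\alpha}(\overline\Gamma)$, define
\[
\varphi_f(\theta):=\frac{\theta-f(\theta)\nabla U(\theta)}{|\theta-f(\theta)\nabla U(\theta)|},\qquad z_f\circ\varphi_f:=(1+f)U .
\]
Then $\varphi_f$ is a diffeomorphism of $\overline\Gamma$ onto a closed domain. The function $z_f$ is positive inside this domain and vanishes on its boundary, and we extend it by zero.

Geometrically, the graph of $U$ in $S\times[0,\infty)$ is moved in the direction $(-\nabla U,U)$. Along $\partial\Gamma$ this direction is tangent to $S\times\{0\}$. It is transversal to the graph, because its scalar product with $(-\nabla U,1)$ is
\[
m:=|\nabla U|^2+U>0\quad\text{on }\overline\Gamma .
\]
By the inverse function theorem, if $u_i\to U$ in a neighborhood of $S$, then for large $i$ we have $u_i|_S=z_{f_i}$, with $f_i\to0$ smoothly. We also set
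\[
R_1(f):=\big(\Delta z_f+(d-1)z_f\big)\circ\varphi_f\ \text{ on }\overline\Gamma,\qquad R_2(f):=\big(1-|\nabla z_f|^2\big)\circ\varphi_f\ \text{ on }\partial\Gamma .
\]

\begin{lemma}\label{L:LS}
There are $C$ and $\vartheta\in(0,\frac12]$, depending on $U$, such that for all sufficiently small $f\in C^{2,\alpha}(\overline\Gamma)$,
\[
|E(z_f)-E(U)|^{1-\vartheta}\le C\big(\|R_1(f)\|_{C^\alpha(\overline\Gamma)}+\|R_2(f)\|_{C^{1,\alpha}(\partial\Gamma)}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal X:=C^{2,\alpha}(\overline\Gamma)$ and $\mathcal Y:=C^\alpha(\overline\Gamma)\times C^{1,\alpha}(\partial\Gamma)$. We pair them by $\langle(a,b),h\rangle:=\int_\Gamma ah+\int_{\partial\Gamma}bh$. Pulling back by $\varphi_f$, we can write
\[
\mathcal E(f):=E(z_f)=\int_\Gamma F(\theta,f,\nabla f).
\]
The integrand $F(\theta,s,p)$ is obtained from polynomials in $(s,p)$, with smooth coefficients, by taking products, quotients and square roots. The denominators and radicands are positive at $(s,p)=0$. Thus $\mathcal E$ is analytic near $0\in\mathcal X$, and $d\mathcal E(f)h=\langle M(f),h\rangle$ for the analytic map
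\[
M(f):=(F_s-\operatorname{div}F_p,\ F_p\cdot n)\in\mathcal Y .
\]
Here $n$ is the outer conormal of $\partial\Gamma$.

If $z$ varies with velocity $\dot z$, and the boundary of its positivity set moves with outer normal speed $V$, then
\[
\dot E=-2\int_{\{z>0\}}\big(\Delta z+(d-1)z\big)\dot z+\int_{\partial\{z>0\}}(1-|\nabla z|^2)V .
\]
When $f$ varies in the direction $h$, both $\dot z\circ\varphi_f$ and $V\circ\varphi_f$ are pointwise multiples of $h$. At $f=0$ they equal $mh$ and $h$. Therefore
\begin{equation}\label{M}
M(f)=\big(-2a_fR_1(f),\ b_fR_2(f)\big),
\end{equation}
where $a_f$ and $b_f$ are smooth functions of $(\theta,f,\nabla f)$ with $a_0=m$ and $b_0=1$. In particular $M(0)=0$, and the linearization $L:=DM(0)$ is
\[
Lh=\big(-2m(\Delta+d-1)(mh),\ \ 2\partial_n(mh)-h\,\partial_n|\nabla U|^2\big).
\]
This is a Robin problem for $mh$, so $L:\mathcal X\to\mathcal Y$ is Fredholm of index zero. It is symmetric for the pairing, being the Hessian of $\mathcal E$.

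We now follow \cite{S83}. Let $\Pi$ be the $L^2(\Gamma)$ projection onto $\ker L$, and let $N(f):=M(f)+(\Pi f,0)$. If $Lh+(\Pi h,0)=0$, then pairing with $\Pi h$ gives $\Pi h=0$. Hence $Lh=0$, and so $h=\Pi h=0$. It follows that $DN(0)$ is invertible, and that $N$ has an analytic local inverse $\Psi$.

Given a small $f$, put $k:=\Pi f$ and $\tilde f:=\Psi(k,0)$. Since $f=\Psi(M(f)+(k,0))$, we have $\|f-\tilde f\|_{\mathcal X}\le C\|M(f)\|_{\mathcal Y}$. Thus $\|M\|_{\mathcal Y}\le C\|M(f)\|_{\mathcal Y}$ on the segment from $f$ to $\tilde f$, and
\[
|\mathcal E(f)-\mathcal E(\tilde f)|\le C\|M(f)\|_{\mathcal Y}^2 .
\]
The function $g(k):=\mathcal E(\Psi(k,0))$ is analytic on a neighborhood of $0$ in the finite-dimensional space $\ker L$. \L ojasiewicz's gradient inequality gives $\vartheta\in(0,\frac12]$ such that
\[
|g(k)-g(0)|^{1-\vartheta}\le C|\nabla g(k)|\le C\|M(\tilde f)\|_{\mathcal Y}\le C\|M(f)\|_{\mathcal Y}.
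\]
The last two displays and \eqref{M} prove the lemma.
\end{proof}

For $u\in\C(B_4)$ with $0\in\FB(u)$, and for $t\le0$, let
\[
b(t):=w(t+1)-w(t-1).
\]
By Proposition \ref{P:compact}(1), both $|w(t)|$ and $b(t)$ are bounded in terms of $\C$.

\begin{lemma}\label{L:local}
Let $u_i\in\C(B_4)$ with $0\in\FB(u_i)$, and suppose that $u_i\to U$ in $B_e$. Let $\vartheta$ be as in Lemma \ref{L:LS}. Then for large $i$,
\[
|w_i(0)-\Theta(U)|^{2-2\vartheta}\le C(U)\,b_i(0).
\]
\end{lemma}

\begin{proof}
We drop the index $i$ and write $b=b(0)$. The function $Z:=x\cdot\nabla u-u$ is harmonic in $\{u>0\}$. Since $|\nabla u|=1$ along the free boundary, $\nabla^2u\,\nu=(\partial_{\nu\nu}u)\nu$ there. As $Z=x\cdot\nu$ on the free boundary, this gives
\[
\partial_\nu Z=(\partial_{\nu\nu}u)Z .
\]
In $\{\frac12\le|x|\le2\}$, the domain and the coefficient of this Robin problem are uniformly smooth, by Proposition \ref{P:compact}(3). Elliptic estimates and \eqref{mono} yield
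\[
\|Z\|_{C^3(\Omega(u)\cap\{3/4\le|x|\le4/3\})}\le C\|Z\|_{L^2(\{1/2<|x|<2\})}\le Cb^{1/2}.
\]
At $t=0$ we have $z_t=Z$ and $z_{tt}=x\cdot\nabla Z-Z$. In the variables $(t,\theta)$, equation \eqref{EL} reads
\[
\Delta_Sz+(d-1)z=-z_{tt}-d\,z_t\ \text{ in }\{z>0\},\qquad 1-|\nabla_Sz|^2=z_t^2\ \text{ on }\partial\{z>0\}.
\]
Write $u|_S=z_f$. Then the right-hand side in Lemma \ref{L:LS} is at most $Cb^{1/2}$.

Identity \eqref{link} holds at $t=0$, because both of its sides are continuous there. Applied to $U$, it gives $E(U)=d\,\Theta(U)$. Hence
\[
|w(0)-\Theta(U)|\le Cb^{1/(2-2\vartheta)}+Cb\le Cb^{1/(2-2\vartheta)} .\qedhere
\]
\end{proof}

The next step removes the assumption that $u$ is close to a cone.

\begin{proposition}\label{P:uniform}
The set $\D$ is finite. There are $C$ and $\vartheta\in(0,\frac12]$, depending only on $\C$, such that for every $u\in\C(B_4)$ with $0\in\FB(u)$,
\[
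\dist(w(t),\D)^{2-2\vartheta}\le C\,b(t)\qquad\text{for all }t\le0 .
\]
\end{proposition}

\begin{proof}
If cones $U_i$ converge to $U$, then Lemma \ref{L:local} applies with $b_i=0$. It gives $\Theta(U_i)=\Theta(U)$ for large $i$. The set of cones is compact, so $\D$ is finite.

By scaling, it suffices to prove the inequality at $t=0$. If it fails for all choices of constants, there are $u_i$ with
\begin{equation}\label{contra}
\dist(w_i(0),\D)^{2-2/i}>i\,b_i(0).
\end{equation}
Then $b_i(0)\to0$. A subsequence converges to some $u\in\C(B_4)$, and by \eqref{mono} the function $Z=x\cdot\nabla u-u$ vanishes almost everywhere in $\{e^{-1}<|x|<e\}$.

By the maximum principle, every component of $\{u>0\}\cap B_e$ meets this annulus. Since $Z$ is harmonic on each component, it vanishes on all of them. So $u$ is one-homogeneous in $B_e$, where it agrees with its blow-up $U$ at the origin. Now $w_i(0)\to\Theta(U)\in\D$, and Lemma \ref{L:local} contradicts \eqref{contra} for large $i$.
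\end{proof}

\begin{proof}[Proof of Theorem \ref{T:length}]
Define the increasing function
\[
G(a):=\int_0^a\dist(\sigma,\D)^{\vartheta-1}\,d\sigma .
\]
Because $\D$ is finite, $|G(a)-G(a')|\le C|a-a'|^\vartheta$. For $\sigma\in[w(t-1),w(t+1)]$, Proposition \ref{P:uniform} gives
\[
\dist(\sigma,\D)\le\dist(w(t),\D)+b(t)\le Cb(t)^{1/(2-2\vartheta)} .
\]
Integrating over this interval, which has length $b(t)$, we find
\[
G(w(t+1))-G(w(t-1))\ge c\,b(t)^{1/2}.
\]
On the other hand, $\int_{t-1}^t\|z_t\|_{L^2(S)}\le b(t)^{1/2}$ by \eqref{mono} and the Cauchy--Schwarz inequality.

Let $n:=\lfloor-\log s\rfloor$, and sum over $t=0,-1,\dots,-n$. The sum telescopes, and we obtain
\[
\int_{\log s}^0\|z_t\|_{L^2(S)}\,dt\le C\big(G(w(1))-G(w(-n-1))\big)\le C\big(W(u;0,3)-W(u;0,s/3)\big)^\vartheta .
\]
The left-hand side equals $\int_s^1\|\partial_ru_{0,r}\|_{L^2(S)}\,dr$.
\end{proof}

\section{Free boundaries near a singular point}

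We begin with two ways of straightening a free boundary. Let $U$ be a cone, and let $\Gamma=\{U>0\}\cap S$. Fix normal coordinates $(\theta,s)\in\partial\Gamma\times(-3s_0,3s_0)$ on $S$ in which $\Gamma=\{s>0\}$.

\begin{definition}
A solution $u$ is \emph{conical over $U$ on $(a,b)$} if it has no singular point in $\{a<|x|<b\}$ and there is a smooth function $\xi:(a,b)\times\partial\Gamma\to[-s_0/4,s_0/4]$ with the following property. For each $r\in(a,b)$, the set $r^{-1}\Omega(u)\cap S$ equals $\{s\ge\xi(r,\theta)\}$ inside the coordinate neighborhood and equals $\overline\Gamma$ outside it.
\end{definition}

Fix $\eta\in C_c^\infty(-2s_0,2s_0)$ with $\eta=1$ on $[-s_0,s_0]$ and $|\eta'|\le2/s_0$. For a smooth cutoff $\zeta(r)\in[0,1]$, define a map by
\begin{equation}\label{chi}
(r,\theta,s)\longmapsto\big(r,\ \theta,\ s-\zeta(r)\eta(s)\xi(r,\theta)\big),
\end{equation}
and by the identity outside the coordinate neighborhood. This is a diffeomorphism of the annulus which preserves each sphere about the origin. It is the identity where $\zeta=0$, and it carries $\Omega(u)$ to $\Omega(U)$ where $\zeta=1$. When $a=0$, it extends to a homeomorphism fixing the origin.

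\begin{lemma}\label{L:conical}
There is $\delta(U)>0$ such that the following holds. If $u\in\C(B_b)$, $0\in\FB(u)$, and $\|u_{0,r}-U\|_{L^2(S)}\le\delta(U)$ for all $r\in(a,b)$, then $u$ is conical over $U$ on $(2a,b/2)$.
\end{lemma}

\begin{proof}
The function $\xi$ is unique when it exists, so it suffices to construct it near each radius. If the lemma is false, there are $u_i$ satisfying the hypothesis with constants tending to zero, and radii $r_i\in(2a_i,b_i/2)$ near which $\xi$ does not exist. A subsequence of $(u_i)_{0,r_i}$ converges in $B_2$, and the limit equals $U$ on $\{\frac12<|x|<2\}$. By Lemma \ref{L:cones} and Proposition \ref{P:compact}(3), the convergence is smooth near $S$. This is a contradiction.
\end{proof}

We say that closed sets $K_i$ \emph{converge smoothly} to a smooth closed domain $K$ if, on each compact set and for large $i$, $K_i$ is obtained from $K$ by displacing $\partial K$ along a normal graph, and the graph functions tend to zero in every $C^k$ norm.

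\begin{definition}
Let $O$ be open, $\Sigma\subset O$ finite, and $K$ closed. Suppose that $K$ is a smooth domain in $O\setminus\Sigma$, and that near each point of $\Sigma$ it is a cone over a smooth domain of the sphere. Closed sets $K_i$ \emph{settle to $(K,\Sigma)$ in $O$} if they converge smoothly to $K$ in $O\setminus\Sigma$ and coincide with $K$ on a fixed neighborhood of $\Sigma$.
\end{definition}

\begin{lemma}\label{L:isotopy}
Let $B$ be a ball. Suppose that $K_i$ settle to $(K,\Sigma)$ in a neighborhood of $\overline B$, that $\Sigma\subset B$, and that $\partial K$ is transversal to $\partial B$. Then for large $i$ there is a diffeomorphism of $\overline B$ which is the identity near $\Sigma$ and maps $K_i\cap\overline B$ onto $K\cap\overline B$. If $K_i=K$ on a fixed neighborhood of $\partial B$, it can be taken to be the identity near $\partial B$.
\end{lemma}

\begin{proof}
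Away from $\Sigma$, choose a vector field that is transversal to $\partial K$ and tangent to $\partial B$. Its flow gives coordinates $(y,s)$ near the compact part of $\partial K\cap\overline B$ where $K_i$ may differ from $K$. In these coordinates $\partial K_i=\{s=\xi_i(y)\}$, with $\xi_i\to0$ smoothly and $\xi_i=0$ near $\Sigma$. Take the map $(y,s)\mapsto(y,s-\eta(s)\xi_i(y))$, where $\eta$ is a fixed cutoff equal to $1$ near $0$.
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{P:induction}
Let $u_i\to u_\infty$ in $D$. Let $N\Subset D$ be an open ball whose center is the only singular point of $u_\infty$ in $\overline N$. After passing to a subsequence, there are a closed set $K$, a finite set $\Sigma\subset N$, and homeomorphisms $\psi_i$ of $D$, all equal to the identity outside one compact subset of $N$, such that:
\begin{enumerate}
\item $\psi_i$ maps $\Sing(u_i)\cap N$ onto $\Sigma$ and is a diffeomorphism away from $\Sing(u_i)\cap N$;
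\item the sets $\psi_i(\Omega(u_i))$ settle to $(K,\Sigma)$ in a neighborhood of $\overline N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let the center of $N$ be the origin, and let $\Theta:=\Theta(u_\infty,0)\in\D$. Since $\D$ is finite, we may assume that the proposition holds whenever the density at the center is less than $\Theta$.

Let $U$ be a blow-up of $u_\infty$ at $0$, and let $\delta:=\delta(U)$. With $C$ and $\vartheta$ as in Theorem \ref{T:length}, choose $\beta>0$ such that
\[
C(2\beta)^\vartheta<\delta/2,\qquad \Theta-\beta>\omega/2 .
\]
After a dilation we may assume that
\begin{equation}\label{start}
B_8\Subset N,\qquad \|u_\infty-U\|_{L^2(S)}<\delta/2,\qquad W(u_\infty;0,3)<\Theta+\beta .
\end{equation}

\emph{Step 1: the center and the scale.}
For $x\in\FB(u_i)\cap\overline B_1$, define
\[
r_i(x):=\inf\{r\in(0,1]:W(u_i;x,r)\ge\Theta-\beta\},
\]
with $\inf\emptyset:=1$. Since $W$ is continuous, and monotone in $r$, the function $r_i(\cdot)$ is lower semicontinuous. Let $x_i$ be a point where it attains its minimum $r_i$.

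There are $y_i\in\FB(u_i)$ with $y_i\to0$. For each fixed $r\in(0,1]$, we have $W(u_i;y_i,r)\to W(u_\infty;0,r)\ge\Theta$. Hence $r_i\to0$.

If $x$ is a limit point of $(x_i)$, then $x\in\FB(u_\infty)$ and $W(u_\infty;x,r)\ge\Theta-\beta>\omega/2$ for all $r\in(0,1)$. So $x$ is singular, and therefore $x=0$. Thus $x_i\to0$.

Choose diffeomorphisms which are the identity outside $B_8$, equal the translation by $-x_i$ on $B_6$, and tend smoothly to the identity. After applying them, we may work in $B_5$ with $\tilde u_i:=u_i(x_i+\cdot)$. Note that $\tilde u_i\to u_\infty$ and $0\in\FB(\tilde u_i)$.

\emph{Step 2: the conical region.}
For large $i$, the last two inequalities in \eqref{start} also hold for $\tilde u_i$. Moreover $W(\tilde u_i;0,r)\ge\Theta-\beta$ for $r>r_i$. Theorem \ref{T:length} gives
\begin{equation}\label{neck}
\|(\tilde u_i)_{0,r}-U\|_{L^2(S)}\le\delta\qquad\text{for }3r_i<r\le1 .
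\end{equation}
By Lemma \ref{L:conical}, $\tilde u_i$ is conical over $U$ on $(6r_i,\frac12)$. In the same way, $u_\infty$ is conical over $U$ on $(0,\frac12)$.

Fix a cutoff $\zeta^{\rm out}$ equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac13$. Fix a cutoff $\zeta^{\rm in}$ equal to $0$ for $r\le7$ and to $1$ for $r\ge8$. Let $\chi_i$ be the map \eqref{chi} for $\tilde u_i$ with the cutoff $\zeta^{\rm out}(r)\zeta^{\rm in}(r/r_i)$, where the second factor is omitted if $r_i=0$. Let $\chi_\infty$ be the map \eqref{chi} for $u_\infty$ with the cutoff $\zeta^{\rm out}$. Put
\[
L_i:=\chi_i(\Omega(\tilde u_i)),\qquad L_\infty:=\chi_\infty(\Omega(u_\infty)).
\]
Then $L_i=\Omega(U)$ in $\{8r_i<|x|<\frac14\}$, and $L_\infty=\Omega(U)$ in $B_{1/4}$. By Proposition \ref{P:compact}(3), $L_i$ converges smoothly to $L_\infty$ away from the origin.

Suppose that $r_i=0$ along a subsequence. Then $\Theta(u_i,x_i)\ge\Theta-\beta>\omega/2$, so $x_i$ is a singular point, and for large $i$ it is the only one in $N$. Also $L_i=L_\infty$ in $B_{1/4}$. The proposition then holds with $K=L_\infty$ and $\Sigma=\{0\}$. From now on we assume that $r_i>0$.

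\emph{Step 3: the blow-up has only singular points of lower density.}
Along a subsequence, $v_i:=(u_i)_{x_i,r_i}$ converges to some $v\in\C(\R^d)$ with $0\in\FB(v)$. By \eqref{neck} and Lemma \ref{L:conical}, $v$ is conical over $U$ on $(6,\infty)$. Hence $\Sing(v)$ is a finite subset of $\overline B_6$.

Let $p\in\FB(v)$, and choose $p_i\in\FB(v_i)$ with $p_i\to p$. For large $i$, the point $x_i+r_ip_i$ lies in $\FB(u_i)\cap B_1$. Since $r_i$ is the minimum of $r_i(\cdot)$, we have $W(v_i;p_i,r)<\Theta-\beta$ for all $r<1$. In the limit,
\[
\Theta(v,p)\le\Theta-\beta<\Theta .
\]
We may therefore apply the induction hypothesis to $v_i\to v$ in disjoint balls, contained in $B_7$ and centered at the points of $\Sing(v)$. If $v$ has no singular point, nothing is done at this stage.

The rescaled maps $r_i^{-1}\chi_i(r_i\,\cdot)$ are the identity on $B_7$. They converge smoothly on compact sets to the map \eqref{chi} for $v$ with the cutoff $\zeta^{\rm in}$. Composing them with the homeomorphisms given by induction, we turn $\Omega(v_i)$ into sets that settle, in $B_{10}$, to a pair $(K',\Sigma')$. Here $\Sigma'\subset B_7$ and $K'=\Omega(U)$ outside $\overline B_8$. The sets themselves equal $\Omega(U)$ in $\{8<|x|<1/(4r_i)\}$.

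Apply Lemma \ref{L:isotopy} with $B=B_9$. After one more diffeomorphism, compactly supported in $B_9$, the sets coincide with $K'$ throughout $B_{1/(4r_i)}$.

\emph{Step 4: shortening the conical region.}
Return to the original scale. We have transformed $\Omega(u_i)$ into a set that equals $r_iK'$ in $B_{1/4}$ and equals $L_i$ outside $B_{9r_i}$. For large $i$, choose a smooth function $h_i$ with $h_i'>0$ and
\[
h_i(r)=\frac r{80r_i}\quad\text{for }r\le10r_i,\qquad h_i(r)=r\quad\text{for }r\ge\tfrac16 .
\]
The radial diffeomorphism $x\mapsto h_i(|x|)\,x/|x|$ preserves the cone $\Omega(U)$. It therefore carries our set to one that equals $\frac1{80}K'$ in $B_{1/4}$ and equals $L_i$ outside $B_{1/6}$.

These sets settle to $(K,\Sigma)$, where $\Sigma:=\frac1{80}\Sigma'$, and where $K$ equals $\frac1{80}K'$ in $B_{1/4}$ and $L_\infty$ outside $B_{1/6}$. This proves (2).

For large $i$, every singular point of $u_i$ in $N$ lies in one of the balls used in Step 3, by Proposition \ref{P:compact}(3) and Step 2. All our maps are diffeomorphisms, except those given by induction. Hence (1) follows from the induction hypothesis.
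\end{proof}

We can now prove the two finiteness theorems.

\begin{proof}[Proof of Theorem \ref{T:main}]
(1) If $\FB(u)$ misses $\overline B_{3/2}$, we use the model $K=\emptyset$ or $K=\overline B_1$. The remaining $u\in\C(B_2)$ form a set $\mathcal S$ that is compact for locally uniform convergence.

Fix $u_\infty\in\mathcal S$. By Lemma \ref{L:cones} and Sard's theorem, there is $r\in(1,\frac32)$ such that $\partial B_r$ avoids $\Sing(u_\infty)$ and is transversal to $\FB(u_\infty)$. The same is true for all $u\in\mathcal S$ near $u_\infty$. Call two such solutions \emph{equivalent} if some homeomorphism of $\overline B_r$ matches their closed positive phases and their singular sets, and is a diffeomorphism away from the singular sets.

Let $u_i\to u_\infty$. Apply Proposition \ref{P:induction} in disjoint balls, compactly contained in $B_r$, around the finitely many singular points of $u_\infty$ in $B_r$. Then apply Lemma \ref{L:isotopy} with $B=B_r$ and rescale. We find that, along a subsequence, all the $u_i$ are carried to one and the same model. In particular, they are equivalent to each other.

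It follows that some neighborhood of $u_\infty$ in $\mathcal S$ meets only finitely many equivalence classes. Otherwise we could choose pairwise inequivalent $u_i\to u_\infty$. Each of these classes is represented by a model, as we see by applying the preceding paragraph to a constant sequence, with the same $r$. Finitely many such neighborhoods cover $\mathcal S$, and (1) follows.

(2) The case $\FB(u)=\emptyset$ is trivial, so assume that $0\in\FB(u)$. Then $W(u;0,\cdot)$ is bounded. Applying Theorem \ref{T:length} to $u_{0,R}$ and letting $R\to\infty$, we get
\[
\int_1^\infty\|\partial_ru_{0,r}\|_{L^2(S)}\,dr<\infty .
\]
Hence $u_{0,r}$ converges to a cone $U$ as $r\to\infty$. By Lemma \ref{L:conical}, $u$ is conical over $U$ on $(R_0,\infty)$ for some $R_0$.

Let $\chi$ be a map \eqref{chi} whose cutoff vanishes near $r=R_0$ and equals $1$ for $r\ge2R_0$. For $R>4R_0$, let $\sigma:\R^d\to B_R$ be a radial diffeomorphism that is the identity on $B_{3R_0}$. Then $\chi^{-1}\circ\sigma\circ\chi$ is a diffeomorphism from $\R^d$ to $B_R$. It fixes $\Sing(u)$ and maps $\Omega(u)$ onto $\Omega(u)\cap B_R$. Now apply (1) to $u_{0,4R_0}$, and take $R=4R_0r$.
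\end{proof}

\begin{proof}[Proof of Theorem \ref{T:classical}]
In case (1), let $x\in\FB(u)$ and $B_r(x)\Subset B_2$. Then $B_{2r}(x)\subset B_4$ and $W(u;x,r/2)\le W(u;x,1)$. By Lemma \ref{L:classical}(1), $u|_{B_2}$ belongs to class (B), with constants depending only on $\delta$. In case (2), the two parts of Lemma \ref{L:classical} show that $u$ belongs to that class on $\R^3$. In both cases Theorem \ref{T:main} applies.

For $\delta=0$, take the planar solution of \cite{BSS76}, whose zero set is a periodic row of disjoint bounded holes, and extend it to $\R^3$ independently of the third variable. Its zero set has infinitely many components, so (2) fails. By Lemma \ref{L:classical}(2), it satisfies $W\le\omega$ at every free boundary point and every scale. Its rescalings $u_{0,R}$ have arbitrarily many components of the zero set meeting $B_1$, so (1) fails as well.
\end{proof}

\end{document}
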